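# Beyond one half: nonvanishing of central L-values of Maass forms and of newforms of prime level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that at least $512/999=51.25\ldots\%$ of the even Hecke–Maass cusp forms for $SL_2(\mathbb Z)$ have a nonzero central $L$-value. We also prove that more than half of the even newforms of weight 2 and large prime level do. The previous record in both families was one half, the barrier identified by Iwaniec and Sarnak. The proof evaluates the mollified second moment for a mollifier longer than the square root of the conductor. It uses the recently established zero-free half-plane for Dirichlet $L$-functions, and no hypothesis on automorphic $L$-functions.

## 1. Introduction

Let $u_j$ run over the Hecke–Maass cusp forms for $SL_2(\mathbb Z)$, with Laplace eigenvalues $\frac14+t_j^2$. For a prime $q$, let $H_2(q)$ be the set of newforms of weight 2 on $\Gamma_0(q)$. Call a form *even* if its root number is $+1$. In both families asymptotically half of the forms are even. The central value is zero for odd forms and nonnegative for even forms [KaS, G]. It is expected to be nonzero for almost all even forms.

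### Previous results

- S. Liu [L] proved that $L(\frac12,u_j)\neq0$ for a positive proportion of the $u_j$. Balkanova, Huang and Södergren [BHS] obtained the proportion $\frac12-o(1)$ of the even forms.
- After work of Duke [Du], VanderKam [V] and Kowalski–Michel [KM], Iwaniec and Sarnak [IS] proved that $L(\frac12,f)\ge(\log q)^{-2}$ for a proportion at least $\frac12-o(1)$ of the even $f\in H_2(q)$. They also showed that any constant larger than $\frac12$ in statements of this kind would rule out Landau–Siegel zeros.
- To my knowledge, $\frac12$ has been exceeded in these families only by assuming the Riemann hypothesis for the automorphic $L$-functions themselves. In that way Iwaniec, Luo and Sarnak [ILS] obtain $9/16$ for holomorphic forms.

Some information on zeros of Dirichlet $L$-functions is therefore unavoidable if one wants to pass $\frac12$. We quote the following theorem as a black box. It appears in a recent preprint with an accompanying Lean formalization; see [BL] for an account and a refinement.

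**Theorem Q** (OpenAI [O, Theorem 1.1]). *No Dirichlet $L$-function, including $\zeta(s)$, has a zero with $\operatorname{Re}s>7/8$.*

### New results

**Theorem 1.** *For every fixed $0\le a<1$,*
$$\liminf_{T\to\infty}\frac{\#\{u_j\text{ even}:\ aT<t_j\le T,\ L(\frac12,u_j)\ge(\log T)^{-2}\}}{\#\{u_j\text{ even}:\ aT<t_j\le T\}}\ \ge\ \frac{512}{999}.$$

**Theorem 2.** *There is an absolute $\delta_0>0$ such that, for all large primes $q$, a proportion at least $\frac12+\delta_0$ of the even $f\in H_2(q)$ satisfy $L(\frac12,f)\ge(\log q)^{-2}$.*

Both theorems count forms without harmonic weights. The winding quotient of $J_0(q)$ has dimension $\#\{f\in H_2(q):L(\frac12,f)\ne0\}$, and it has finitely many rational points [KL]. So Theorem 2 improves the constant $\frac14$ of [IS] in the following statement.

**Corollary.** *There is an absolute $\delta_1>0$ such that, for all large primes $q$, the Jacobian $J_0(q)$ has a quotient of dimension at least $(\frac14+\delta_1)\dim J_0(q)$ with finite Mordell–Weil group over $\mathbb Q$.*

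The value $7/8$ is not essential. Throughout, $\sigma_0\in[\frac12,1)$ is any number such that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>\sigma_0$, and
$$\kappa_1=\min\Big(\frac{25}{512},\frac{1-\sigma_0}2\Big),\qquad \kappa_2=\min\Big(\frac1{128},\frac{1-\sigma_0}2\Big).$$
We prove Theorem 1 with the constant $1/(2-\kappa_1)>\frac12$, and Theorem 2 with $\delta_0=\delta_0(\sigma_0)$. Theorem Q is used only to take $\sigma_0=7/8$.

### Method

In a family of conductor $Q$, a mollifier of length $Q^{\Delta/2}$ gives the proportion $\Delta/(1+\Delta)$ of the even forms. For $\Delta>1$ the second moment contains sums
$$\sum_{m_1,m_2}\mu(m_1)\mu(m_2)\,d(m_1m_2+\nu k),\qquad \nu=1\text{ or }q,$$
whose trivial bound exceeds the main term by a power of $Q$. Proposition 5 saves a power in these sums. Small divisors of $m_1m_2+\nu k$ are handled by the zero-free half-plane and the large sieve. Divisors near the square root lead to a determinant equation, whose solutions we count spectrally. We compare two ranges of divisors, so the main terms cancel exactly and no singular series has to be computed.

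The decomposition into sums of types I and II follows work on the Titchmarsh divisor problem [F, BFI, P, Dr, DT]. Treating a large shift by a Hecke operator is an idea of [ABL]. Section 3 adapts the automorphic kernel method of Grimmelt and Merikoski [GM] and the density argument of Sarnak and Xue [SX]. The shape of the mollifier comes from [IS, KMV], and the removal of harmonic weights is a variant of [KM]. As in [L], we use Motohashi's formula and discard the continuous spectrum by positivity.

## 2. Conventions

Put $\theta=7/64$. Let $k^*$ be the largest squarefull divisor of $|k|$, and let $(h,q^\infty)$ be the largest divisor of $h$ composed of primes dividing $q$. Dyadic partitions use a fixed smooth $\psi$ supported in $[\frac12,2]$, with $\sum_{j\ge0}\psi(t/2^j)=1$ for $t\ge1$. Other auxiliary letters are local to each section.

Let $x$ be large. A second parameter $Z\in[2,x]$ measures tolerable losses. In Sections 3 and 4 all size parameters lie between $x^{-O(1)}$ and $x^{O(1)}$. We write:

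- $A\approx B$ if $Z^{-O(1)}\le A/B\le Z^{O(1)}$;
- $A\prec B$, or $A=O_\prec(B)$, if $|A|\ll_\varepsilon x^\varepsilon Z^{O_\varepsilon(1)}B$ for every $\varepsilon>0$.

A *weight* is a smooth function on $\mathbb R^n$, supported where all coordinates are positive and $\approx1$, whose derivatives of order $j$ are $\ll_jZ^{O_j(1)}$. For fixed $\varepsilon$, each estimate below uses boundedly many derivatives of the weights and depends polynomially on their sizes. We may therefore separate the variables in a weight by Mellin inversion.

By the Borel–Carathéodory and three circles theorems, $1/L(s,\chi)\ll(r(1+|s|))^\varepsilon$ for $\chi$ modulo $r$ and $\operatorname{Re}s\ge\sigma_0+\varepsilon$. Hence, for a weight $W$ and $r,b,M\le x^{O(1)}$,
$$\sum_{(m,b)=1}\mu(m)\chi(m)W(m/M)\prec M^{\sigma_0}.\tag{2.1}$$

## 3. A determinant equation

### 3.1. Spectral preliminaries

In this section $q\ge1$ is any integer. Put $G=SL_2(\mathbb R)$, $\Gamma=\Gamma_0(q)$ and $a(y)=\operatorname{diag}(y^{1/2},y^{-1/2})$. Fix a Haar measure on $G$, so that $\operatorname{vol}(\Gamma\backslash G)\prec q$. Let $R$ be the right regular representation on $L^2(\Gamma\backslash G)$.

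Let $\mathcal S$ be a $\Gamma$-bi-invariant set of integer matrices with a fixed positive determinant. Write $\gamma^*=\gamma/\sqrt{\det\gamma}$ and
$$T_{\mathcal S}v(g)=\sum_{\gamma\in\Gamma\backslash\mathcal S}v(\gamma^*g).$$
This operator commutes with $R$ and has norm at most $|\Gamma\backslash\mathcal S|$. For $(n,q)=1$, let $\mathcal O(n)$ be the set of integer matrices of determinant $n$ whose lower left entry is divisible by $q$. Then $T_n=T_{\mathcal O(n)}$ is the usual self-adjoint Hecke operator, and $T_n^2=\sum_{l\mid n}(n/l)T_{l^2}$.

Decompose $L^2(\Gamma\backslash G)=\mathbb C\oplus\bigoplus_\vartheta\mathcal H_\vartheta$. Here $\mathcal H_0$ is tempered, and for $\vartheta>0$ the space $\mathcal H_\vartheta$ is a multiple of the complementary series with eigenvalue $\frac14-\vartheta^2$. By Kim–Sarnak [KiS], only $\vartheta\le\theta$ occur. Together with Deligne's bound, their theorem also gives $\|T_n\|\le d(n)n^{1/2+\theta}$ on each $\mathcal H_\vartheta$.

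Let $v_m$ be the component of $v$ of weight $2m$, and let $v_{m,\vartheta}$ be its projection to $\mathcal H_\vartheta$. Put $\mathcal A_tv(g)=\int_{SO(2)}v(gka(e^t))\,dk$. We need two facts about matrix coefficients:
$$|\langle R(g)v_{m,\vartheta},v'_{n,\vartheta}\rangle|\ll_\varepsilon(1+|m|)(1+|n|)\|g\|^{-1+2\vartheta+\varepsilon}\|v_{m,\vartheta}\|\,\|v'_{n,\vartheta}\|,\tag{3.1}$$
$$\|\mathcal A_tv_{m,\vartheta}\|^2\gg(1+|m|)^{-1}e^{(2\vartheta-1)t}\|v_{m,\vartheta}\|^2\qquad(\vartheta>0,\ e^t\ge2+|m|).\tag{3.2}$$

For $\vartheta=0$, (3.1) is in [CHH]. For $\vartheta>0$, put $\sigma=\frac12+\vartheta$. Realize the complementary series on the circle, with the $\sigma$-th power of the Poisson kernel as multiplier. The characters $e_m$ are orthogonal, with $\|e_m\|^2=(1-\sigma)_{|m|}/(\sigma)_{|m|}$. Bounding a Fourier coefficient by the $L^1$ norm gives (3.1). Expanding the multiplier gives, for $m\ge0$ and $\rho=\tanh(t/2)$,
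$$\frac{\|\mathcal A_te_{\pm m}\|}{\|e_{\pm m}\|}=\frac{\sqrt{(\sigma)_m(1-\sigma)_m}}{m!}\,\rho^m(1-\rho^2)^{1-\sigma}\,{}_2F_1(1-\sigma,m+1-\sigma;m+1;\rho^2).$$
The first factor is $\asymp(1+m)^{-1/2}$, the hypergeometric series is at least 1, and $\rho^m\gg1$ when $e^t\ge2+m$. This proves (3.2).

For $U\ge1$ define
$$N_U(v)=\sum_{m\in\mathbb Z}(1+|m|)\Big(\sum_\vartheta U^{2\vartheta}\|v_{m,\vartheta}\|^2\Big)^{1/2}.$$

**Lemma 3.** *Fix $\phi\in C_c^5(G)$ and let $v(g)=\sum_{\gamma\in\Gamma}\phi(a(y)^{-1}\gamma g)$. For $(n,q)=1$,*
$$N_U(T_nv)^2\prec n\Big(1+y+\frac1{qy}+\frac{nU}q\Big).$$

*Proof.* For $z$ in the upper half-plane, let $w_t(z)=\#\{\gamma\in\Gamma:\operatorname{dist}(\gamma z,iy)\le t+C\}$, where $C$ is large in terms of $\phi$. Then $(T_nv)_m(g)\ll(1+|m|)^{-5}T_nw_0(gi)$. A proportion $O(e^{-t})$ of a hyperbolic circle of radius $t$ lies in any given disc of radius $C$. Hence, for $t\ge0$,
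$$\mathcal A_t|(T_nv)_m|(g)\ll(1+|m|)^{-5}e^{-t}\,T_nw_t(gi).\tag{3.3}$$

For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ put
$$\|\gamma\|_y^2=a^2+b^2/y^2+c^2y^2+d^2=2\det(\gamma)\cosh\operatorname{dist}(\gamma iy,iy).$$
Two discs of radius $t+C$ with centres at distance $D$ meet in area $O(e^{t-D/2})$. The formula for $T_n^2$ therefore gives
$$\|T_nw_t\|^2\ll ne^t\sum_{l\mid n}\ \sum_{\gamma\in\mathcal O(l^2),\ \|\gamma\|_y\ll ne^t}\|\gamma\|_y^{-1}.$$

We count the $\gamma\in\mathcal O(l^2)$ with $\|\gamma\|_y\le B$, where $B\ge1$. There are $\ll(1+By)(1+B/(qy))$ pairs $(b,c)$. If $ad\ne0$, the divisor bound controls $(a,d)$. The matrices with $ad=0$ number $\ll Bl^\varepsilon$. Summing dyadically over $B$, we get
$$\|T_nw_t\|^2\ll(ne^t)^{1+\varepsilon}\Big(1+y+\frac1{qy}+\frac{ne^t}q\Big).$$

The case $t=0$ bounds $\|(T_nv)_m\|$, and hence the tempered part. For $\vartheta>0$, use (3.2) and (3.3) with $e^t=U(2+|m|)$. In total,
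$$\sum_\vartheta U^{2\vartheta}\|(T_nv)_{m,\vartheta}\|^2\prec(1+|m|)^{-7}\,n\Big(1+y+\frac1{qy}+\frac{nU}q\Big).$$
The lemma follows on summing over $m$. ∎

### 3.2. The count

**Proposition 4.** *Let $r,s\ge1$, $h\ne0$ and $e$ be integers, and put $q=rs$. Write $|h|=h_0h_1h_2$, where $h_2=(h,q^\infty)$, $(h_0,h_1)=1$ and $h_1\le Z^{O(1)}q$. Let $A_i,B_i$ be nonzero reals with $s|A_1B_1|\approx r|A_2B_2|\approx X$. Let $\mathcal W=W(a_1/A_1,b_1/B_1,a_2/A_2,b_2/B_2)$, where $W$ is a weight. Then*
$$\sum_{\substack{sa_1b_1-ra_2b_2=h\\a_1b_1\equiv e\ (r)}}\mathcal W=\mathfrak c\iiint\mathcal W\,\frac{da_1}{|a_1|}\frac{da_2}{|a_2|}\,du+O_\prec\Big((h_2XY_1Y_2)^{1/2}\Big(h_0+\frac X{q^2}\Big)^\theta\Big).$$
*In the integral, $b_1=u/a_1$ and $b_2=(su-h)/(ra_2)$. The constant $\mathfrak c$ depends only on $r,s,h,e$, and*
$$Y_1=1+\frac{|A_1|}{r|A_2|}+\frac{|A_2|}{s|A_1|},\qquad Y_2=1+\frac{|B_2|}{s|A_1|}+\frac{|A_1|}{r|B_2|}.$$

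No coprimality of $r$, $s$ and $h$ is assumed.

*Proof.* Changing the signs of $a_1,a_2,e$ if necessary, we may assume $h>0$.

*Step 1: matrices.* Let $\Lambda$ be the set of matrices
$$\begin{pmatrix}sa_1&b_2\\qa_2&sb_1\end{pmatrix},\qquad a_i,b_i\in\mathbb Z.$$
The solutions form the subset $\mathcal S=\mathcal S(h,e)$ defined by $\det=sh$ and $a_1b_1\equiv e\pmod r$. Multiplication on either side by an element of $\mathcal O(n)$ preserves $\Lambda$ and multiplies $a_1b_1\bmod r$ by $n$. In particular, $\mathcal S$ is $\Gamma$-bi-invariant.

Put $h'=h_0h_1$ and $\mathcal S'=\mathcal S(h_2,e\overline{h'})$, with the inverse taken modulo $r$. Since $(h',sh_2)=1$, the row lattice of $\gamma\in\mathcal S$ lies in a unique sublattice of $\mathbb Z^2$ of index $h'$. So there is a unique $\delta\in\Gamma\backslash\mathcal O(h')$ for which $\gamma\delta^{-1}$ is integral. As $h'\gamma\delta^{-1}\in\Lambda$ and $(h',q)=1$, we have $\gamma\delta^{-1}\in\mathcal S'$. Therefore
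$$T_{\mathcal S}=T_{h_1}T_{h_0}T_{\mathcal S'}.$$
Put $D=|\Gamma\backslash\mathcal S'|$.

*Step 2: the spectral estimate.* Let $y_1=|A_1|/(r|A_2|)$, $y_2=|B_2|/(s|A_1|)$ and $V=X/h$. Then $Y_i=1+y_i+1/(qy_i)$. Our sum equals
$$\sum_{\gamma\in\mathcal S}F\big(a(y_1)^{-1}\gamma^*a(y_2)\big),$$
where $F(g)$ is $W$ evaluated at the entries of $g$, each divided by a constant of absolute value $\approx V^{1/2}$. The support of $F$ has measure $\prec V$, and $\|g\|^2\approx V$ on it. Left and right invariant vector fields are linear in the entries, so every fixed invariant derivative of $F$ is $\prec1$.

Apply a compactly supported parametrix of a high power of an invariant elliptic operator on each side. This writes $F$ as a sum of four convolutions $\phi_1*F'*\check\phi_2$. Here $\phi_1,\phi_2\in C_c^5(G)$ are fixed, $\check\phi(g)=\overline{\phi(g^{-1})}$, and $F'$ is a fixed invariant derivative of $F$. Put $v_i(g)=\sum_{\gamma\in\Gamma}\phi_i(a(y_i)^{-1}\gamma g)$. By unfolding, each convolution contributes
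$$\int_GF'(z)\,\big\langle R(z^{-1})T_{h_0}T_{\mathcal S'}v_1,\ T_{h_1}v_2\big\rangle\,dz.$$

The projections to the constants add up to $|\Gamma\backslash\mathcal S|\operatorname{vol}(\Gamma\backslash G)^{-1}\int_GF$. Haar measure is proportional to $da_1\,db_1\,da_2/|a_2|$, so this has the form of the stated main term. By (3.1) and Cauchy–Schwarz, for any $U_1,U_2\ge1$ the rest is
$$\prec V^{1/2}h_0^{1/2+\theta}D\Big(1+\frac V{U_1U_2}\Big)^\theta N_{U_1}(v_1)\,N_{U_2}(T_{h_1}v_2).$$
Take $U_1=q$ and $U_2=1+q/h_1$. Lemma 3 then gives
$$\sum\mathcal W=\frac{|\Gamma\backslash\mathcal S|}{\operatorname{vol}(\Gamma\backslash G)}\int_GF+O_\prec\Big(D\Big(\frac{XY_1Y_2}{h_2}\Big)^{1/2}\Big(h_0+\frac X{q^2}\Big)^\theta\Big).\tag{3.4}$$

*Step 3: the bound $D\prec h_2$.* Apply (3.4) to $\mathcal S'$ itself, with
$$Z=2,\quad X=(xqh_2)^{10},\quad A_1=B_1=(X/s)^{1/2},\quad A_2=B_2=(X/r)^{1/2},$$
and with a fixed $W\ge0$ equal to 1 on $[\frac18,8]^4$. Then $Y_i\ll1$. The main term is $\gg DX/(h_2\operatorname{vol}(\Gamma\backslash G))$, and it dominates the error $O_\prec(DX^{1/2+\theta})$.

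On the other hand, $a_1b_1$ takes $O(X/q)$ values, so the sum is $\prec X/q$ by the divisor bound. Hence $D\prec h_2$. Inserting this in (3.4) completes the proof. ∎

## 4. The correlation estimate

**Proposition 5.** *Let $M_1M_2=x$ with $M_1,M_2\le x^{2/3}$. Let $b,n_0,k$ be integers with $1\le b\le x^{O(1)}$ and $0<|n_0|\le Z$. Assume one of the following:*

*(i) $\nu=1$, $\kappa=\kappa_1$ and $0<|k|\le x^{2\kappa}$;*

*(ii) $\nu\approx x$ is prime, $\kappa=\kappa_2$ and $0<|k|\le Z^{O(1)}$.*

*Put $u=n_0m_1m_2+\nu k$. Then, for every weight $W$,*
$$\sum_{(m_1m_2,b)=1}\mu(m_1)\mu(m_2)\,d(u)\,W\Big(\frac{m_1}{M_1},\frac{m_2}{M_2},\frac ux\Big)\prec\sqrt{k^*}\,x^{1-\kappa}.$$

*Proof.* We may assume that $Z$ is at most a small fixed power of $x$, since otherwise the bound is trivial. Separating variables, we may also assume that $W=W_1W_2W_3$ is a product of weights in one variable.

Choose a smooth $\omega$ vanishing on $[2,\infty)$, with $\omega(t)+\omega(1/t)=1$. Then $d(u)=2\sum_{a\mid u}\omega(a/\sqrt u)$. A dyadic partition in $a$ writes $d(u)W_3(u/x)$ as a sum of $O(\log x)$ functions
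$$\tau_A(u)=\sum_{a\mid u}F(a/A,u/x),\qquad1\le A\le Z^{O(1)}x^{1/2}.$$
Here $F$ is a weight supported in $[\frac12,2]$ in its first variable.

Put $R=x^{1/2-\kappa}$. If $A>R$, write $\tau_A=\tau_R+\tau^\flat$, where $\tau_R$ is formed with the *same* $F$. It remains to treat $\tau_A$ for $A\le R$, and $\tau^\flat=\tau_A-\tau_R$ for $A>R$.

### Step 1: small divisors

After separating variables again, it suffices to bound
$$\sum_{a\le2R}\Big|\sum_{\substack{n_0m_1m_2\equiv-\nu k\ (a)\\(m_1m_2,b)=1}}\mu(m_1)\mu(m_2)W_1(m_1/M_1)W_2(m_2/M_2)\Big|.$$
The numbers $g_i=(m_i,a)$ divide $k$. Put $g=(a,n_0g_1g_2)$. There are $\prec1$ triples $(g_1,g_2,g)$, and we fix one.

Since $m_i$ is squarefree, $m_i=g_im_i'$ with $(m_i',ab)=1$. The congruence is either insoluble or places $m_1'm_2'$ in one reduced class modulo $a/g$. Detect this class by characters, and write $a/g=re$, where $r$ is the conductor. The contribution is
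$$\prec\sum_{e\le2R}\frac1e\sum_{r\le2R}\frac1r\sum_{\substack{\chi\ (r)\\\text{primitive}}}|S_1S_2|,\qquad S_i=\sum_{(m,beg)=1}\mu(m)\chi(m)W_i\Big(\frac{g_im}{M_i}\Big).$$
Fix $e$ and restrict to $r\asymp R_0$. By (2.1) and by the multiplicative large sieve, the inner sums are
$$\prec\min\Big(R_0x^{\sigma_0},\ \frac{x^{1/2}}{R_0}\big(R_0+M_1^{1/2}\big)\big(R_0+M_2^{1/2}\big)\Big)\ll x^{(1+\sigma_0)/2}+x^{5/6}+Rx^{1/2}\ll x^{1-\kappa}.$$

### Step 2: decomposition of the sum with $\tau^\flat$

Let $\mu_0$ be $\mu$ restricted to $[1,x^{1/5}]$. On $[1,x^{4/5}]$ we have Heath-Brown's identity
$$\mu=\sum_{j=1}^4(-1)^{j-1}\binom4j\mu_0^{*j}*1^{*(j-1)}.$$
Also $\mu\cdot1_{(\cdot,b)=1}=\mu*1_{\cdot\mid b^\infty}$. Only $\prec1$ integers up to $x$ divide $b^\infty$. So the terms in which such a factor exceeds $x^{1/5}$ contribute $\prec x^{4/5}$.

Apply these identities to $m_1$ and $m_2$, regard $|n_0|$ as one more factor, partition dyadically, and separate variables. This gives $\prec1$ sums over boundedly many variables, of sizes $N_i$ with $\prod N_i\approx x$. The coefficients are $\prec1$, and every variable with $N_i>x^{1/4}$ carries a smooth weight.

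Fix a large constant $C$. Call a sum *type II* if some subproduct $N$ of the $N_i$ lies in $[x^{2\kappa},Z^Cx^{1/4}]$.

Suppose a sum is not of type II. Since $4\kappa<\frac14$, the $N_i\le Z^Cx^{1/4}$ have product less than $x^{2\kappa}$. At most three other variables remain. Keep the two largest, of sizes $L_1\ge L_2$; if there is only one, add a variable equal to 1. Merge all the other variables into one of size $D$. This gives a *type I* sum, with
$$DL_1L_2\approx x,\qquad D\prec x^{1/3+4\kappa/3}.\tag{4.1}$$

### Step 3: type II sums

For a type II sum $\Sigma$, Cauchy–Schwarz gives
$$|\Sigma|^2\prec\frac xN\sum_{n_1,n_2\asymp N}\Big|\sum_{m\in\mathbb Z}\tau^\flat(n_1m+\nu k)\overline{\tau^\flat(n_2m+\nu k)}\Big|.$$
The terms with $n_1=n_2$ contribute $\prec x^2/N\le x^{2-2\kappa}$.

For $n_1\ne n_2$, expand the inner sum into four correlations of $\tau_{A_1}$ with $\tau_{A_2}$, where $A_1,A_2\in\{A,R\}$. The equations $a_ib_i=n_im+\nu k$ $(i=1,2)$ have a common solution $m\in\mathbb Z$ exactly when
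$$n_2a_1b_1-n_1a_2b_2=\nu k(n_2-n_1),\qquad a_1b_1\equiv\nu k\pmod{n_1}.$$
Apply Proposition 4 with $(r,s)=(n_1,n_2)$, $B_i=x/A_i$, $X=xN$ and $h_0=\nu$. The condition on $h_1$ holds because $h_1\ll|k|N$. Each ratio of two of $A_1,A_2,B_2$ is $\prec x/R^2=x^{2\kappa}\le N$, so $Y_1,Y_2\prec1$.

The main term is
$$\mathfrak c\iiint F\Big(\frac{a_1}{A_1},\frac ux\Big)\overline{F\Big(\frac{a_2}{A_2},\frac{n_2u-h}{n_1x}\Big)}\,\frac{da_1}{a_1}\frac{da_2}{a_2}\,du,\qquad h=\nu k(n_2-n_1).$$
It does not depend on $A_1$ or $A_2$. Hence the four main terms cancel.

A prime dividing both $n_2-n_1$ and $n_1n_2$ divides $n_1$. Therefore
$$h_2\le k^*(k,n_1)(k,n_2)\,(n_2-n_1,n_1^\infty).$$
We have $\sum_{n\ll N}(k,n)\prec N$ and $\sum_{0<|j|\ll N}(j,n_1^\infty)\prec N$. By Cauchy–Schwarz, $\sum_{n_1\ne n_2}h_2^{1/2}\prec\sqrt{k^*}N^2$. Thus
$$|\Sigma|^2\prec x^{2-2\kappa}+\sqrt{k^*}\,(xN)^{3/2}(\nu+x/N^3)^\theta.$$
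The last term increases with $N$. At $N\approx x^{1/4}$ its exponent of $x$ is
$$\tfrac{15}8+\tfrac\theta4=2-\tfrac{25}{256}\quad\text{in case (i)},\qquad\tfrac{15}8+\theta=2-\tfrac1{64}\quad\text{in case (ii)}.$$
In both cases this is at most $2-2\kappa$.

### Step 4: type I sums

We must bound
$$\Sigma=\sum_{m\asymp D}\Big|\sum_{l_1,l_2}V_1(l_1/L_1)V_2(l_2/L_2)\,\tau^\flat(\pm ml_1l_2+\nu k)\Big|,$$
where $V_1,V_2$ are weights.

First suppose $L_1>x^{1/2+\varepsilon}$. Put $n=\pm ml_2$ and $\varrho(g)=g\,1_{g\mid k}$. Poisson summation gives, up to a negligible error,
$$\sum_{l_1}V_1\Big(\frac{l_1}{L_1}\Big)\tau_A(nl_1+\nu k)=\int V_1\Big(\frac t{L_1}\Big)\sum_a\frac{\varrho((a,n))}aF\Big(\frac aA,\frac{nt+\nu k}x\Big)dt.$$
Write $\varrho((a,n))=\sum_{g\mid(a,n)}(\mu*\varrho)(g)$, where $(\mu*\varrho)(g)\prec|k|$. Then use
$$\sum_{g\mid a}\frac1aF(a/A,v)=\frac1g\int F(t,v)\frac{dt}t+O_\prec(1/A).$$
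The same formulas hold with $R$ in place of $A$, and the main terms cancel. Hence $\Sigma\prec x|k|/R\prec x^{1/2+3\kappa}$, which suffices.

Now suppose $L_1\le x^{1/2+\varepsilon}$. For $A_1\in\{A,R\}$, apply Proposition 4 with
$$(r,s)=(m,1),\quad h=e=\nu k,\quad h_1=1,\quad X=x,\quad(B_1,A_2,B_2)=(x/A_1,L_2,\pm L_1).$$
The main term is independent of $A_1$, so it cancels. We have $h_0\le\nu|k|$ and $h_2\le k^*(k,m)$. Up to factors $x^\varepsilon$,
$$Y_1\prec1+L_2/R\prec1+x^\kappa D^{-1/2},\qquad Y_2\prec1+L_1/R\prec x^\kappa.$$
Therefore
$$\Sigma\prec\sqrt{k^*}\,x^{(1+\kappa)/2}\,D\,(1+x^\kappa D^{-1/2})^{1/2}(\nu|k|+x/D^2)^\theta.$$
This increases with $D$, so we may insert the upper bound (4.1).

- In case (i) the exponent of $x$ is $\frac{167}{192}+\frac{37}{24}\kappa$. This is at most $1-\kappa$ because $\kappa\le\frac{25}{488}$.
- In case (ii) it is $\frac{181}{192}+\frac{11}6\kappa$. This is at most $1-\kappa$ because $\kappa\le\frac{11}{544}$. ∎

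## 5. From moments to nonvanishing

### 5.1. The two families

Write $\lambda(n)$ for the normalized Hecke eigenvalues of a form and $L$ for its central value.

*Maass forms.* Put $Q=T^2$ and $J=300$. Fix a nonzero even real polynomial $p$, and set
$$h(t)=\frac{t^2+\frac14}{T^2}\Big(\frac tT\Big)^{2J}p(t/T)^2e^{-t^2/T^2},\qquad H=\frac1{\pi^2}\int_{\mathbb R}t\tanh(\pi t)h(t)\,dt\asymp T^2.$$
Summing over forms of both parities, define
$$\mathbb E[X]=\frac1H\sum_j\frac{2h(t_j)X(u_j)}{L(1,\mathrm{sym}^2u_j)},\qquad\widetilde{\mathbb E}[X]=\mathbb E[X]+\frac1{\pi H}\int_{\mathbb R}\frac{h(t)X(E_t)}{|\zeta(1+2it)|^2}\,dt.$$
The Eisenstein series $E_t$ has real eigenvalues $\lambda(n)=\sum_{ab=n}(a/b)^{it}$ and central value $L=|\zeta(\frac12+it)|^2$.

*Prime level.* Put $Q=q$ and
$$\mathbb E[X]=\widetilde{\mathbb E}[X]=\frac{2\pi^2}q\sum_{f\in H_2(q)}\frac{X(f)}{L(1,\mathrm{sym}^2f)}.$$

In both cases the large sieve holds ([DI, Theorem 2], [IK, Chapter 7]):
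$$\mathbb E\Big|\sum_{n\le N}a_n\lambda(n)\Big|^2\ll\Big(1+\frac{N^{1+\varepsilon}}Q\Big)\sum|a_n|^2.\tag{5.1}$$

**Proposition 6.** *For Maass forms, fix $1<\Delta<1/(1-\kappa_1)$. For prime level, let $\Delta=1+\eta$ with $\eta=\eta(\sigma_0)>0$ sufficiently small. Put $M=Q^{\Delta/2}$. There is $\delta>0$ such that the following hold for each fixed $n_0\ge1$, as $Q\to\infty$.*

*(A) $\mathbb E[\lambda(n_0)]\to1_{n_0=1}$.*

*(B) If $x_m\ll\log^2Q$, then*
$$\sum_{m\le M}\frac{x_m}{\sqrt m}\Big(\mathbb E[L\lambda(n_0m)]-\frac1{\sqrt{n_0m}}\Big)\ll Q^{-\delta}.$$

*(C) For a suitable $c_Q=O(1)$, independent of $\ell$, put*
$$\mathcal R(\ell)=\widetilde{\mathbb E}[L^2\lambda(\ell)]-\frac{d(\ell)}{\sqrt\ell}\Big(\log\frac Q\ell+c_Q\Big).$$
*Let $1\le M_1,M_2\le2M$ and $1\le b\le Q$. Let $W$ be smooth and supported in $[\frac12,2]^2$, with derivatives of order $j$ bounded by $O_j(1)$. Then*
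$$\frac1{\sqrt{M_1M_2}}\sum_{(m_1m_2,b)=1}\mu(m_1)\mu(m_2)W\Big(\frac{m_1}{M_1},\frac{m_2}{M_2}\Big)\mathcal R(n_0m_1m_2)\ll Q^{-\delta}.\tag{5.2}$$

We prove this in Sections 6 and 7. First we deduce Theorems 1 and 2 from it.

### 5.2. Approximating the harmonic weight

Let $\mu_{ST}$ be the product of the Sato–Tate measures on the variables $\lambda(p)$. The $\lambda(n)$ are orthonormal for it. By (A), $\mathbb E[w]\to\int w\,d\mu_{ST}$ for every polynomial $w$ in finitely many $\lambda(p)$. Put $\Omega=L(1,\mathrm{sym}^2)/\zeta(2)$.

**Lemma 7.** *For every $\varepsilon_1>0$ there is a square $w$ of a real polynomial in finitely many $\lambda(p)$ such that $\limsup\mathbb E|\Omega-w|^2\le\varepsilon_1^2$. Moreover, $\mathbb E[\Omega]\to1$.*

*Proof.* Fix a smooth $V$ equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. We have $\sum\lambda(n^2)n^{-s}=L(s,\mathrm{sym}^2)/\zeta(2s)$. At level $q$ the Euler factor of $\zeta$ at $q$ is omitted, which changes $\Omega$ only by a factor $1+O(q^{-2})$. A contour shift gives
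$$(1+o(1))\,\Omega=\sum_n\frac{\lambda(n^2)}nV\Big(\frac n{Q^{2/3}}\Big)+O\Big(Q^{-1/3}\int_{\mathbb R}\frac{|L(\frac12+it,\mathrm{sym}^2)|}{(1+|t|)^{20}}\,dt\Big).$$
The error has mean square $o(1)$. For Maass forms this follows from the convexity bound $L(\frac12+it,\mathrm{sym}^2u_j)\ll t_j^{1/2+\varepsilon}(1+|t|)$. At prime level it follows from the standard bound $L(1,\mathrm{sym}^2f)\gg q^{-\varepsilon}$ and the theorem of Iwaniec and Michel [IM]:
$$\sum_{f\in H_2(q)}|L(\tfrac12+it,\mathrm{sym}^2f)|^2\ll q^{1+\varepsilon}(1+|t|)^8.$$

By (5.1), a dyadic block $n\asymp N\ll Q^{2/3}$ has mean square $\ll(1+N^{2+\varepsilon}/Q)/N\ll N^{-1/3}$. Hence $\omega_Y=\sum_{n\le Y}\lambda(n^2)/n$ satisfies
$$\limsup\mathbb E|\Omega-\omega_Y|^2\ll Y^{-1/3}.$$
In particular, $\mathbb E[\Omega]\to1$.

In $L^2(\mu_{ST})$ the $\omega_Y$ converge to a function $\omega_\infty$. It is nonnegative, being also the limit of its positive partial Euler products. Choose a real polynomial $B$ close to $\sqrt{\omega_\infty}$ in $L^4(\mu_{ST})$, and put $w=B^2$. Then $\lim\mathbb E|w-\omega_Y|^2=\int|w-\omega_Y|^2d\mu_{ST}$ is as small as we wish when $Y$ is large. ∎

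### 5.3. The mollified moments

Fix $w$ as in Lemma 7, and put $\bar w=\int w\,d\mu_{ST}\ge1-\varepsilon_1$. Fix $P$ so large that $w$ involves only primes $p\le P$. Put
$$\mathcal P=\prod_{p\le P}p,\qquad\rho=\prod_{p\le P}\Big(1-\frac1p\Big),\qquad\Pi=\prod_{p\le P}\Big(1-\frac{\lambda(p)}{\sqrt p}+\frac1p\Big).$$
Expand $w\Pi=\sum\beta_n\lambda(n)$ and $w\Pi^2=\sum\beta_n'\lambda(n)$. These are finite sums over $n\mid\mathcal P^\infty$. On the support of $\mu_{ST}$,
$$\Pi^{-1}=\sum_{n\mid\mathcal P^\infty}\frac{\lambda(n)}{\sqrt n},\qquad\Pi^{-2}=\frac1\rho\sum_{n\mid\mathcal P^\infty}\frac{d(n)\lambda(n)}{\sqrt n}.$$
Orthonormality therefore gives
$$\sum_n\frac{\beta_n}{\sqrt n}=\bar w,\qquad\sum_n\frac{\beta_n'd(n)}{\sqrt n}=\rho\bar w.\tag{5.3}$$

Take a smooth $\xi\ge0$ supported in $[\frac12,1]$ whose Mellin transform satisfies $\tilde\xi(0)=1$. Put $c=(1-\sigma_0)/10$ and
$$\phi(y)=\frac12\int\log_+^2(yv)\,\xi(v)\frac{dv}v=\frac1{2\pi i}\int_{(c)}y^s\tilde\xi(s)\frac{ds}{s^3}.$$
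The function $\phi$ is smooth and vanishes for $y\le1$. Define
$$x_m=\mu(m)\phi(M/m)1_{(m,\mathcal P)=1},\qquad\mathcal M=\sum_m\frac{x_m\lambda(m)}{\sqrt m}.$$
By (B), (5.3) and a contour shift,
$$\mathbb E[wL\Pi\mathcal M]=\bar w\sum_m\frac{x_m}m+o(1)=\frac{\bar w}\rho\log M+O(1).\tag{5.4}$$

The Hecke relations give
$$\mathcal M^2=\sum_{b,m_1,m_2}\frac{x_{bm_1}x_{bm_2}}{b\sqrt{m_1m_2}}\lambda(m_1m_2).$$
For $(b,\mathcal P)=1$ we have $x_{bm}=\mu(b)\mu(m)\phi(M/(bm))1_{(m,b\mathcal P)=1}$. So, after a dyadic partition, (C) applies with $b\mathcal P$ in place of $b$. Using positivity and (5.3), we obtain
$$\mathbb E[w(L\Pi\mathcal M)^2]\le\widetilde{\mathbb E}[w(L\Pi\mathcal M)^2]=\rho\bar w\big(\mathcal Q(0)\log Q+\mathcal Q'(0)\big)+O(1+|\mathcal Q(0)|),$$
where
$$\mathcal Q(z)=\sum_{b,m_1,m_2}\frac{x_{bm_1}x_{bm_2}\,d(m_1m_2)}{b\,(m_1m_2)^{1+z}}.$$

Insert the integral for $\phi$ twice. The Euler factor of the resulting series at $p>P$ is
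$$1+p^{-1-s_1-s_2}-2p^{-1-s_1-z}-2p^{-1-s_2-z}+3p^{-2-s_1-s_2-2z}.$$
Extracting $\zeta(1+s_1+s_2)\zeta(1+s_1+z)^{-2}\zeta(1+s_2+z)^{-2}$ gives
$$\mathcal Q(z)=\frac1{(2\pi i)^2}\int_{(c)}\int_{(c)}G(s_1,s_2,z)\frac{(s_1+z)^2(s_2+z)^2}{(s_1+s_2)s_1^3s_2^3}M^{s_1+s_2}\,ds_1\,ds_2.$$
The function $G$ is holomorphic for $|\operatorname{Re}s_i|,|z|\le c$ and decays rapidly in $s_1,s_2$. Moreover
$$G_0:=G(0,0,0)=\rho^{-3}A_P,\qquad A_P=\prod_{p>P}\big(1+(p-1)^{-3}\big).$$

At $z=0$ the rational factor is $1/(s_1s_2(s_1+s_2))$. Applying $M\partial_M$ turns it into $1/(s_1s_2)$. Shifting both contours to the line $-c$ then gives $G_0+O(M^{-c})$. Hence $\mathcal Q(0)=G_0\log M+O(1)$.

The $z$-derivative of the rational factor at $z=0$ is $2/(s_1s_2)^2$. The term involving $\partial_zG$ is $O(\log M)$, by the argument just given. Hence $\mathcal Q'(0)=2G_0\log^2M+O(\log M)$. Since $\log Q=(2/\Delta)\log M$, we conclude that
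$$\mathbb E[w(L\Pi\mathcal M)^2]\le\frac{\bar wA_P}{\rho^2}\Big(2+\frac2\Delta+o(1)\Big)\log^2M.\tag{5.5}$$

### 5.4. Proof of Theorems 1 and 2

Let $\mathcal G$ be the set of forms with $L\ge4(\log Q)^{-2}$. By (5.1), $\mathbb E[\mathcal M^2]\ll\log^5Q$. Since $L\ge0$ and $w\Pi$ is bounded, the forms outside $\mathcal G$ contribute $O(\log^{1/2}Q)$ to (5.4). Cauchy–Schwarz and (5.5) now give
$$\liminf\mathbb E[w1_{\mathcal G}]\ge\frac{\bar w}{A_P}\cdot\frac\Delta{2(1+\Delta)}.$$
Let $P\to\infty$ and then $\varepsilon_1\to0$. By Lemma 7,
$$\liminf\frac{\mathbb E[\Omega1_{\mathcal G}]}{\mathbb E[\Omega]}\ge\frac\Delta{2(1+\Delta)}.$$

The factor $\Omega$ cancels the harmonic weight. Every form in $\mathcal G$ is even, and asymptotically half of all forms are even. At prime level $\Delta>1$, so Theorem 2 follows.

For Maass forms the weight $h(t_j)$ remains. The functions $t^{J+1}p(t)e^{-t^2/2}$, with $p$ an even polynomial, are dense in $L^2((0,\infty),t\,dt)$, by completeness of the Laguerre functions. So their squares approximate $1_{(a,1]}$ in $L^1(t\,dt)$. By Weyl's law we may therefore replace $h(t_j)$ by the indicator of $aT<t_j\le T$.

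Finally, let $\Delta\to1/(1-\kappa_1)$. This gives the proportion $1/(2-\kappa_1)$ of the even forms, which is $512/999$ when $\sigma_0=7/8$. ∎

## 6. Proposition 6 for Maass forms

### Parts (A) and (B)

The Kuznetsov formula reads
$$\widetilde{\mathbb E}[\lambda(m)\lambda(n)]=1_{m=n}+\frac1H\sum_{c\ge1}\frac{S(m,n;c)}cH^+\Big(\frac{4\pi\sqrt{mn}}c\Big),\qquad H^+(X)=\frac{2i}\pi\int_{\mathbb R}\frac{J_{2it}(X)}{\cosh\pi t}\,t\,h(t)\,dt.$$
Since $h(-i/2)=0$, we may shift to $\operatorname{Im}t=-1$. Poisson's integral for the Bessel function then gives $H^+(X)\ll X^2$.

The Mehler–Sonine formula gives
$$H^+(X)=\frac2{\pi^2}\int_{\mathbb R}\cos(X\cosh v)g_+(v)\,dv,\qquad g_+(v)=\int_{\mathbb R}t\tanh(\pi t)h(t)e^{2itv}\,dt.$$
Integration by parts shows that $g_+(v)\ll T^2(1+T|v|)^{-2J-2}$. The moments of $g_+$ of order less than $2J$ vanish, because of the zero of $h$ at 0. For all real $v$, the function $\cos(X\cosh v)$ differs from its Taylor polynomial of degree $2J-1$ by $O((1+X)^Jv^{2J})$. Hence $H^+(X)\ll T((1+X)/T^2)^J$.

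The geometric mean of these two bounds is $\ll XT^{-29}$ for $X\le T^{1.8}$. Weil's bound now yields
$$\widetilde{\mathbb E}[\lambda(m)\lambda(n)]=1_{m=n}+O(T^{-20})\qquad(mn\le T^{3.5}).\tag{6.1}$$
The continuous spectrum has mass $O(T^{-1+\varepsilon})$, so (A) follows.

Spectral parameters larger than $T^{1.01}$ contribute negligibly. For the others, the functional equation gives
$$L=\sum_n\frac{\lambda(n)}{\sqrt n}V(n/T^{2.1})+O(T^{-20}),$$
with $V$ as in Lemma 7. For $E_t$ there is an additional polar term $O_A(T^2(1+|t|)^{-A})$. It is negligible against $h$, because of the factor $(t/T)^{2J}$.

Use (6.1), and bound the continuous spectrum by the mean square of $\zeta(\frac12+it)$. This gives $\mathbb E[L\lambda(\ell)]=\ell^{-1/2}+O(T^{-1+\varepsilon})$ for $\ell\le T^{1.3}$. Since $M\le T^{1.06}$, part (B) follows.

### Part (C)

Define
$$\hat h(s)=\int_{\mathbb R}t\,h(t)\frac{\Gamma(s+it)}{\Gamma(1-s+it)}\,dt$$
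for $\operatorname{Re}s>0$, and elsewhere by continuation. For $-\frac32<\sigma<\frac12$, put
$$\Psi^+(y)=\int_{(\sigma)}\Gamma(\tfrac12-s)^2\tan(\pi s)\,\hat h(s)y^s\,ds,\qquad\Psi^-(y)=\int_{(\sigma)}\Gamma(\tfrac12-s)^2\frac{\hat h(s)}{\cos\pi s}y^s\,ds.$$
Our $h$ is even and entire, vanishes at $\pm i/2$, and has Gaussian decay in strips. So Motohashi's formula ([Mo, Lemma 3.8]; see also [BHS, §5]) applies. For every $\ell\ge1$ it states that
$$\begin{aligned}\pi^3H\,\widetilde{\mathbb E}[L^2\lambda(\ell)]={}&\frac{2d(\ell)}{i\sqrt\ell}\Big(\big(\gamma-\log(2\pi\sqrt\ell)\big)\hat h'(\tfrac12)+\tfrac14\hat h''(\tfrac12)\Big)\\&+\sum_{k\ge1}\frac{d(k)d(\ell+k)}{\sqrt k}\Psi^+\Big(\frac k\ell\Big)+\sum_{1\le k<\ell}\frac{d(k)d(\ell-k)}{\sqrt k}\Psi^-\Big(\frac k\ell\Big)\\&+\sum_{k\ge1}\frac{d(k)d(\ell+k)}{\sqrt{\ell+k}}\Psi^-\Big(1+\frac k\ell\Big)-\frac{d(\ell)}{2\sqrt\ell}\Psi^-(1)-12\pi i\,\sigma_{-1}(\ell)\sqrt\ell\,h'(-\tfrac i2).\end{aligned}\tag{6.2}$$

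Differentiating under the integral sign gives $\hat h'(\frac12)=i\pi^3H$ and $\hat h''(\frac12)=4i\pi^3H(\log T+O(1))$. So the first line of (6.2) is exactly the main term in (C), for a suitable $c_Q=O(1)$.

We claim that, for $y>0$, $j\ge0$ and $-\frac32<\sigma<\frac12$,
$$(y\partial_y)^j\Psi^\pm(y)\ll_{j,\sigma}T(T^2y)^\sigma.\tag{6.3}$$
Put $g(v)=\int t\,h(t)e^{-2itv}dt$. Then $g(v)=T^2g_1(Tv)$, where $g_1$ is $e^{-v^2}$ times an odd polynomial of fixed degree with bounded coefficients. Euler's beta integral gives, first for $0<\operatorname{Re}s<\frac12$,
$$\hat h(s)=\frac{2I(s)}{\Gamma(1-2s)},\qquad I(s)=\int_0^\infty g(v)(2\sinh v)^{-2s}\,dv.$$
The function $I$ is holomorphic for $\operatorname{Re}s<1$. Substituting $y=2T\sinh v$ and integrating by parts shows that $I(s)\ll_AT^{1+2\operatorname{Re}s}(1+|s|)^{-A}$.

By Fourier inversion, $I(-\frac12)$ is a multiple of $h(-i/2)$, and so vanishes. This cancels the pole of $1/\cos\pi s$ at $s=-\frac12$. Finally, $\Gamma(\frac12-s)^2/\Gamma(1-2s)$ is bounded on the lines in question. This proves (6.3).

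Put $x=M_1M_2$ and $K=x/T^2$, and let $Z=\max(2,n_0)$. By (6.3) with $\sigma=-1$, the third line of (6.2) is $O(\ell^{1/2+\varepsilon}/T)$. It contributes $O(x^{1+\varepsilon}T^{-3})$ to (5.2), which is acceptable.

Estimated trivially, the $k$-th terms of the second line contribute
$$\ll(xk)^\varepsilon(k/K)^{\sigma-1/2}\tag{6.4}$$
to (5.2). If $x\le T^{1.9}$, take $\sigma$ close to $-\frac32$. The sum over $k$ is then $O(T^{-1/10})$.

Now let $x>T^{1.9}$, so that $M_1,M_2\le x^{2/3}$, and put $\kappa=\kappa_1$. The same choice of $\sigma$ bounds the terms $k>x^{2\kappa}$ by $O(x^\varepsilon K^2x^{-2\kappa})$.

For $k\le x^{2\kappa}$, take $\sigma=-\frac12$. Here $\ell\pm k\asymp x$, and (6.3) lets us absorb $\Psi^\pm(k/\ell)$ into the weight. Proposition 5(i) therefore multiplies the bound (6.4) by $\sqrt{k^*}x^{-\kappa}$. These terms contribute
$$\prec Kx^{-\kappa}\sum_{k\le x}\frac{\sqrt{k^*}}k\prec Kx^{-\kappa}.$$
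Since $Kx^{-\kappa}\ll T^{2\Delta(1-\kappa)-2}$ and $\Delta(1-\kappa)<1$, both ranges of $k$ save a power of $T$. This proves (C). ∎

## 7. Proposition 6 for prime level

The Petersson formula reads
$$\mathbb E[\lambda(\ell)\lambda(n)]=1_{\ell=n}-2\pi\sum_{q\mid c}\frac{S(\ell,n;c)}cJ_1\Big(\frac{4\pi\sqrt{\ell n}}c\Big).$$
With Weil's bound it gives (A).

We use the following case of [DI, Theorem 9]. If $\alpha_\ell$ and $\beta_n$ are supported on $\ell\asymp X$ and $n\asymp N$, and if $C\gg\sqrt{XN}$, then
$$\begin{aligned}\sum_{\ell,n}\alpha_\ell\beta_n&\sum_{q\mid c}\frac{S(\ell,n;c)}cJ_1\Big(\frac{4\pi\sqrt{\ell n}}c\Big)\psi\Big(\frac cC\Big)\\&\ll C^\varepsilon\Big(\frac{\sqrt{XN}}C\Big)^{1/2}\Big(1+\frac Xq\Big)^{1/2}\Big(1+\frac Nq\Big)^{1/2}\|\alpha\|_2\|\beta\|_2.\end{aligned}\tag{7.1}$$

For (B), write $L=\sum\lambda(n)n^{-1/2}V(n/q^{1.01})+O(q^{-20})$. The diagonal gives the main term. For the rest, apply (7.1) with $X\le q^{0.6}$, $N\ll q^{1.01}$ and $C\gg q$. This gives $O(q^{-1/20})$.

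For (C), put $x=M_1M_2$, $\ell=n_0m_1m_2$, $Z=q^\eta$ and $\kappa=\kappa_2$. Then $x\le4qZ$, and $n_0\le Z$ for large $q$. All exponents of $Z$ below are independent of $\eta$ and $n_0$. The approximate functional equation is
$$L^2=\sum_n\frac{d(n)\lambda(n)}{\sqrt n}U\Big(\frac nq\Big),\qquad U(y)=\frac1{\pi i}\int_{(1)}(1-q^{-1-2s})\zeta(1+2s)\Gamma(1+s)^2(4\pi^2y)^{-s}\frac{ds}s.$$
The terms $n>q^{1+\varepsilon}$ are negligible. The Petersson diagonal is $d(\ell)\ell^{-1/2}U(\ell/q)$, and
$$U(\ell/q)=\log\frac q{4\pi^2\ell}+O\big((\ell/q)^{1/2}\big).$$
We take $c_Q=-\log(4\pi^2)$. If $x\le q/Z$, these facts and (7.1) bound (5.2) by $O(q^\varepsilon Z^{-1/4})$.

From now on let $q/Z<x\le4qZ$. Then $q^{1/3}\le M_i\le x^{2/3}$ for small $\eta$.

### The diagonal and the main term

For fixed $m_2$, consider the series $\sum_{(m,b)=1}\mu(m)d(n_0mm_2)m^{-s}$. It equals $\zeta(s)^{-2}$ times a function that is holomorphic and $O(q^\varepsilon)$ for $\operatorname{Re}s\ge\sigma_0+\varepsilon$. Hence, for any weight $W'$,
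$$\sum_{(m_1m_2,b)=1}\mu(m_1)\mu(m_2)d(\ell)W'\Big(\frac{m_1}{M_1},\frac{m_2}{M_2}\Big)\prec M_1^{\sigma_0}M_2\le xq^{-\kappa/2}.\tag{7.2}$$
So the diagonal and the subtracted main term each contribute $\prec q^{-\kappa/2}$ to (5.2).

### Reduction of the off-diagonal terms

Partition $n\asymp N$ and $c\asymp C$ dyadically. By (7.1), the pieces with $C\ge Z^2\sqrt{xN}$ contribute $O(q^\varepsilon Z^{-1/2})$. In the remaining pieces, $N\approx q$ and $c=qc'$ with $c'\ll Z^3$.

It therefore suffices to bound $O(Z^{O(1)}\log q)$ sums of the form
$$\Sigma=\frac1{q^2}\sum_{(m_1m_2,b)=1}\mu(m_1)\mu(m_2)\sum_nd(n)S(\ell,n;c)\,g(n),$$
where $g(n)$ is a weight in $(m_1/M_1,m_2/M_2,n/q)$.

Let $r_c$ be the Ramanujan sum, and put $\mathcal K_+=-2\pi Y_0$ and $\mathcal K_-=4K_0$. By Voronoi's formula [IK, Chapter 4], the sum over $n$ equals
$$\frac{r_c(\ell)}c\int\Big(\log\frac t{c^2}+2\gamma\Big)g(t)\,dt+\sum_\pm\sum_{u\ge1}d(u)\,r_c(\ell\mp u)\,g_\pm(u),$$
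where
$$g_\pm(u)=\frac1c\int\mathcal K_\pm\Big(\frac{4\pi\sqrt{ut}}c\Big)g(t)\,dt.$$
Since $q\nmid\ell$, we have $|r_c(\ell)|\le c'$. So the first term contributes $\prec q^{-1}$ to $\Sigma$.

A trivial estimate and integration by parts give
$$g_\pm(u)\ll q^\varepsilon Z^{O(1)}(1+u/x)^{-2}.$$
Also $\sum_{\ell\asymp x}|r_c(\ell\mp u)|\ll Z^{O(1)}q$ for each $u$. The exponents of $Z$ in these two bounds are absolute. We may thus choose an absolute $C_1$ and smoothly remove the ranges $u\le xZ^{-C_1}$ and $u\ge xZ^{C_1}$, at a total cost of $O(q^\varepsilon Z^{-1})$ in (5.2).

After this truncation, $g_\pm$ is a weight in $(m_1/M_1,m_2/M_2,u/x)$. Indeed, $u\partial_u$ can be moved onto $g$ by integration by parts.

### The remaining terms

Write $r_c(v)=r_{c'}(v)\,(q1_{q\mid v}-1)$.

For the term $-1$, fix $u$ and $m_2$, and split $m_1$ into classes modulo $c'$. After extracting $(m_1,c')$, the estimate (2.1) bounds the sum over each class by $O_\prec(M_1^{\sigma_0})$. This term contributes $\prec q^{-\kappa/2}$ to $\Sigma$.

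For the term $q1_{q\mid v}$, write $u=\pm\ell+qk$, where $|k|\le Z^{O(1)}$. Its contribution is
$$\frac1q\sum_\pm\sum_kr_{c'}(qk)\sum_{(m_1m_2,b)=1}\mu(m_1)\mu(m_2)\,d(u)\,g_\pm(u),\qquad u=\pm n_0m_1m_2+qk.$$
Use (7.2) for $k=0$, and Proposition 5(ii) with $\nu=q$ for $k\ne0$. This contribution is also $\prec q^{-\kappa/2}$.

Take $\varepsilon=\kappa/4$ in the definition of $\prec$. There is then a constant $C_2=C_2(\sigma_0)\ge1$ such that the left side of (5.2) is
$$\ll_\varepsilon q^\varepsilon Z^{-1/4}+Z^{C_2}q^{-\kappa/4}$$
for every $\varepsilon>0$. Any sufficiently small fixed $\eta<\kappa/(4C_2)$ gives (C). This completes the proof of Proposition 6, and hence of Theorems 1 and 2. ∎
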